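\documentclass[12pt]{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\di}{\partial}
\newcommand{\dibar}{\overline\partial}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Coverings by Stein open sets]{Every complex $n$-manifold is a union of $n+1$ Stein open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complex manifold of dimension $n$ can be covered by $n+1$ Stein open sets. This is the least possible number for every compact manifold.
\end{abstract}

\maketitle

\section{The main result}
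\label{sec:main}

Any covering of a complex manifold $X$ by Stein open sets computes the cohomology of coherent analytic sheaves on $X$, and one would like to know how few sets will do. (Manifolds are second countable, and Stein manifolds need not be connected.) If $X$ is compact of dimension $n\ge1$, then at least $n+1$ sets are needed. Indeed, finite intersections of Stein open sets are Stein, so a covering by $n$ of them would give $H^n(X,K_X)=0$ by Leray's theorem, contrary to Serre duality. If $X$ is projective, the complements of $n+1$ hyperplane sections without a common point attain this bound. Do $n+1$ Stein open sets suffice for {\em every} complex manifold of dimension $n$?

This is the analytic counterpart of the problem of the affine covering number, for which see Roth and Vakil \cite{RV}. We have not traced the analytic question to a printed source, and we know of no earlier answer, even for compact surfaces. The closest results are of two kinds. On the one hand, the corresponding convexity statements are known: a connected noncompact $X$ is $n$-complete (Greene and Wu \cite{GW}), and an analytic subset of dimension $d$ has a basis of $(d+1)$-complete neighborhoods (Demailly \cite{D90}). On the other hand, one can cover $X$ by a bounded number of families of small disjoint pieces, as in the work of Forn\ae ss and Stout \cite{FS}. By Lebesgue's covering theorem, that method cannot give fewer than $2n+1$ sets. The projective argument is not available either, since $X$ may have no hypersurfaces and no K\"ahler metric.

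\begin{theorem}
\label{th:main}
Every complex manifold of dimension $n$ is a union of $n+1$ Stein open subsets. For a compact manifold, $n+1$ is the least possible number.
\end{theorem}

We prove a more general statement. Fix a Hermitian metric on $X$, and let $B(x,\delta)$ denote the closed ball of radius $\delta$ about $x$. A closed set $E\subset X$ has {\em Minkowski dimension less than $s$} if for every compact $K\subset E$ there is a $d<s$ such that, for all small $\delta>0$, the set $K$ is covered by at most $\delta^{-d}$ balls $B(x,\delta)$ with $x\in K$. Theorem \ref{th:main} is the case $E=X$, $q=n+1$ of the following result.

\begin{theorem}
\label{th:E}
Let $q\ge 1$ be an integer. A closed set $E$ of Minkowski dimension less than $2q$ in a complex manifold $X$ is contained in a union of $q$ Stein open subsets of $X$.
\end{theorem}

Our starting point is an idea of Forstneri\v c \cite{F}. He built a strongly plurisubharmonic function near a stratified totally real set by cutting off local functions which vanish on the strata, one stratum after another. We apply the same idea to sets of real codimension one, and use it to slice an arbitrary complex manifold into slabs. Unless stated otherwise, strongly plurisubharmonic functions are smooth.

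\begin{proposition}
\label{prop:slabs}
On every complex manifold $X$ there is a proper continuous function $\sigma\colon X\to[0,\infty)$ such that the preimage of each compact interval of length $20$ has a neighborhood carrying a strongly plurisubharmonic function.
\end{proposition}

The example in \cite{F} shows that a strongly plurisubharmonic function $\rho$ need not give rise to any nonconstant holomorphic function. It does give rise to almost holomorphic functions, and these define Stein open sets with thin complements. To state this precisely, let $\rho$ be strongly plurisubharmonic on a complex manifold $W$. A function $t$ on an open set $\Omega\subset W$ is {\em $\rho$-admissible of depth $b>0$} if $t\ge0$, the set $\{x\in\Omega: t(x)\le b\}$ is compact, and
\[
	t=\rho-\frac1k\log|g|
\]
for some integer $k\ge1$ and some zero-free holomorphic function $g$ on $\Omega$. We allow $\Omega$ to be empty, and we put $t=+\infty$ on $W\setminus\Omega$. An admissible function of depth $b$ also has every smaller depth. Replacing $g$ by a power, we can use the same $k$ for finitely many admissible functions.

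The next proposition will be used where two slabs overlap, and the one after it inside a slab.

\begin{proposition}
\label{prop:wall}
Let $\theta^+,\theta^-$ be strongly plurisubharmonic functions on $W$, and let $K\subset W$ be a compact set of Minkowski dimension less than $2q$. There is a $b>0$ such that for every $\eta>0$ there exist $\theta^\pm$-admissible functions $t_1^\pm,\dots,t_q^\pm$ of depth $b$ with
\[
	K\subset\bigcup_{j=1}^q \{t_j^+<\eta\}\cap\{t_j^-<\eta\}.
\]
\end{proposition}

\begin{proposition}
\label{prop:slab}
Let $\rho$ be strongly plurisubharmonic on $W$, let $K\subset W$ be a compact set of Minkowski dimension less than $2q$, let $V\Subset W$ be an open neighborhood of $K$, and let $b>0$. There is a $\kappa>0$ with the following property. Suppose that $t_1,\dots,t_q$ are $\rho$-admissible of depth $b$, that $\eta>0$, and that $\gamma$ is a smooth function on $W$ such that $4\eta\le\gamma\le\kappa$ and $\rho-\gamma$ is strongly plurisubharmonic. Then there are continuous functions $\tau_1,\dots,\tau_q\colon W\to[-\eta,+\infty]$ such that
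\begin{itemize}
\item[(i)] $\tau_j-\gamma$ is smooth and strongly plurisubharmonic on $\{\tau_j<\gamma\}$;
\item[(ii)] $\min\{\tau_j,\kappa\}=\min\{t_j,\kappa\}$ on $W\setminus V$;
\item[(iii)] $\{t_j<\eta\}\subset\{\tau_j<\gamma\}$;
\item[(iv)] the sets $\{\tau_j<\gamma\}$, $j=1,\dots,q$, cover $K$.
\end{itemize}
\end{proposition}

Proposition \ref{prop:slabs} is proved in Sect.\ \ref{sec:strat}, and the other two in Sect.\ \ref{sec:almost}.

The difficulty in combining them is that the Levi forms on adjacent slabs cannot be made to agree unless $X$ is K\"ahler. However, on the overlap both potentials are positive combinations of the same two strongly plurisubharmonic functions. We can therefore use the same two holomorphic functions on both sides, raised to different powers.

\smallskip
\noindent{\it Proof of Theorem \ref{th:E}.}
Let $\sigma$ be given by Proposition \ref{prop:slabs}. For $m\in\Z$ put
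\begin{align*}
	W_m&=\{10m-5<\sigma<10m+15\},\\
	Z_m&=W_{m-1}\cap W_m=\{|\sigma-10m|<5\},\\
	V_m&=\{10m+3<\sigma<10m+7\},\\
	K_m&=E\cap\{10m+4\le\sigma\le10m+6\},\\
	K'_m&=E\cap\{|\sigma-10m|\le4\}.
\end{align*}
The sets $Z_m$ are pairwise disjoint, and the compact sets $K_m\subset V_m$ and $K_m'\subset Z_m$ cover $E$. Some of these sets are empty, which does no harm. Choose a strongly plurisubharmonic function $\rho_m$ near the compact set $\ol W_m$.

{\em Step 1: The constants.}
For a sufficiently large integer $A_m\ge2$, the functions
\[
	\theta_m^+=\frac{A_m\rho_{m-1}-\rho_m}{A_m-1},\qquad
	\theta_m^-=\frac{A_m\rho_m-\rho_{m-1}}{A_m-1}
\]
are strongly plurisubharmonic on $Z_m$. They satisfy
\begin{equation}
\label{eq:atoms}
	\rho_{m-1}=\frac{A_m\theta_m^++\theta_m^-}{A_m+1},\qquad
	\rho_m=\frac{\theta_m^++A_m\theta_m^-}{A_m+1}.
\end{equation}
Let $b_m$ be the number given by Proposition \ref{prop:wall} for $Z_m$, $\theta_m^\pm$ and $K_m'$. Let $\kappa_m$ be the number given by Proposition \ref{prop:slab} for $W_m,\rho_m,K_m,V_m$ and the depth
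\[
	b'_m=\min\Bigl\{\frac{b_m}{A_m+1},\frac{b_{m+1}}{A_{m+1}+1}\Bigr\}.
\]
Fix smooth functions $p_m,p_m'\ge0$ on $X$ with $p_m+p_m'\ge1$ such that, for any numbers $c_m>0$, the function $\gamma_m=c_mp_m+c_{m+1}p'_m$ satisfies
\begin{equation}
\label{eq:gamma}
	\gamma_m=\begin{cases}
	2A_mc_m & \text{on } \{\sigma\le10m-1\},\\
	c_m & \text{on } \{10m\le\sigma\le10m+3\},\\
	c_{m+1} & \text{on } \{10m+7\le\sigma\le10m+10\},\\
	2A_{m+1}c_{m+1} & \text{on } \{\sigma\ge10m+11\}.
	\end{cases}
\end{equation}
This is possible because the four sets are closed and disjoint. Now choose the numbers $c_m$ so small that, for every $m$,
\begin{equation}
\label{eq:small}
	\gamma_m\le\min\Bigl\{\kappa_m,\frac1{1+|m|}\Bigr\}\quad\text{on } W_m
\end{equation}
and $\rho_m-\gamma_m$ is strongly plurisubharmonic on $W_m$. Each $c_m$ has to satisfy only finitely many upper bounds. Put $\eta_m=\frac14\min\{c_m,c_{m+1}\}$, so that $\gamma_m\ge4\eta_m$.

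{\em Step 2: The functions.}
Apply Proposition \ref{prop:wall} on $Z_m$ with $\eta=\min\{\eta_{m-1},\eta_m\}$ to obtain functions $t^\pm_{m,j}$, $j=1,\dots,q$. We suppress the index $j$ until Step 4. Write $t_m^\pm=\theta_m^\pm-k^{-1}\log|f^\pm|$, and let $\Omega_m\subset Z_m$ be the open set where both functions are finite. Put
\[
	t_m^L=\frac{A_mt_m^++t_m^-}{A_m+1},\qquad
	t_m^R=\frac{t_m^++A_mt_m^-}{A_m+1}.
\]
By \eqref{eq:atoms}, on $\Omega_m$ we have
\[
	t_m^L=\rho_{m-1}-\frac{\log|(f^+)^{A_m}f^-|}{(A_m+1)k},\qquad
	t_m^R=\rho_m-\frac{\log|f^+(f^-)^{A_m}|}{(A_m+1)k}.
\]
Since $t_m^\pm\ge0$, the set where either of these functions is at most $b_m/(A_m+1)$ is a closed subset of the compact set $\{t_m^+\le b_m\}\cap\{t_m^-\le b_m\}$. Hence $t_m^L$ is $\rho_{m-1}$-admissible and $t_m^R$ is $\rho_m$-admissible, both of depth $b_m/(A_m+1)$. Moreover,
\begin{equation}
\label{eq:compare}
	t_m^R\le A_mt_m^L,\qquad t_m^L\le A_mt_m^R.
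\end{equation}

The sets $\Omega_m,\Omega_{m+1}\subset W_m$ are disjoint. The function $t_m$ which equals $t_m^R$ on $\Omega_m$ and $t_{m+1}^L$ on $\Omega_{m+1}$ is thus $\rho_m$-admissible of depth $b'_m$. Apply Proposition \ref{prop:slab} on $W_m$ to these $q$ functions, with $\gamma=\gamma_m$ and $\eta=\eta_m$. We obtain $q$ functions $\tau_m$. Put
\[
	\psi_m=\tau_m-\gamma_m,\qquad O_m=\{10m-2<\sigma<10m+12\},
\]
and define
\[
	\psi(x)=\max\{\psi_m(x): x\in O_m\},\qquad U=\{x\in X:\psi(x)<0\}.
\]
At each point the maximum is taken over one or two indices.

{\em Step 3: The set $U$ is Stein.}
The set of indices in the maximum is locally constant away from the level sets $\sigma=10m\pm2$. Consider the open band
\[
	\{10m-3<\sigma<10m-1\}.
\]
It is disjoint from $V_{m-1}\cup V_m$, and on it $\gamma_{m-1}=c_m$ and $\gamma_m=2A_mc_m$. Suppose that $\psi_{m-1}<0$ at a point of this band. By \eqref{eq:small} and property (ii), we have $\tau_{m-1}=t_m^L<c_m$ at this point. By \eqref{eq:compare}, $t_m^R<A_mc_m<\gamma_m\le\kappa_m$, so (ii) also gives $\tau_m=t_m^R$. Therefore
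\[
	\psi_m=t_m^R-2A_mc_m<-A_mc_m\le t_m^L-c_m=\psi_{m-1}.
\]
It follows that $\min\{\psi,0\}=\min\{\psi_{m-1},0\}$ throughout the band. The same argument, with the two sides interchanged, gives $\min\{\psi,0\}=\min\{\psi_m,0\}$ on $\{10m+1<\sigma<10m+3\}$.

Thus $\min\{\psi,0\}$ is continuous on $X$, and $U$ is open. By (i), the function $\psi$ is locally on $U$ the maximum of at most two smooth strongly plurisubharmonic functions. By \eqref{eq:small},
\[
	\psi_m\ge-\eta_m-\gamma_m\ge-\frac{2}{1+|m|}\quad\text{on } W_m.
\]
Hence $\sigma$ is bounded on the closed set $\{\psi\le-s\}$ for every $s>0$, and this set is compact. So $-1/\psi$ is a continuous strongly plurisubharmonic exhaustion function on $U$. A complex manifold with such a function is Stein, by Narasimhan's version \cite{N} of Grauert's theorem.

{\em Step 4: The sets $U_1,\dots,U_q$ cover $E$.}
A point $x\in K_m$ belongs to $O_l$ only for $l=m$. By (iv) we have $\psi_{m,j}(x)<0$ for some $j$, so $x\in U_j$.

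A point $x\in K_m'$ belongs to $O_l$ at most for $l=m-1$ and $l=m$. For some $j$, both numbers $t^\pm_{m,j}(x)$ are less than $\min\{\eta_{m-1},\eta_m\}$, and hence so are $t^L_{m,j}(x)$ and $t^R_{m,j}(x)$. By (iii), both $\psi_{m-1,j}(x)$ and $\psi_{m,j}(x)$ are negative, so again $x\in U_j$.
\qed
\smallskip

\begin{remark}
We may apply Theorem \ref{th:E} with $X$ replaced by any open neighborhood of $E$. Hence $E$ has a basis of neighborhoods, each of which is a union of $q$ Stein open sets. For an analytic subset of dimension $d$ we can take $q=d+1$, since its Minkowski dimension is at most $2d$ by Lelong's lower bound for the volume. This is a covering counterpart of the theorem of Demailly quoted above. For a closed real submanifold of dimension $l$ we can take $q=\lfloor l/2\rfloor+1$.
\end{remark}

\begin{remark}
The bound on the dimension in Theorem \ref{th:E} is sharp for every $q$. A compact complex submanifold of dimension $q$ has Minkowski dimension $2q$, and it is not covered by $q$ Stein open sets. For $q=1$ there are also examples containing no complex curves. The perturbed projective line in \cite{F} has no Stein neighborhood, although each of its neighborhoods contains two Stein open sets which cover it.
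\end{remark}


\section{Strongly plurisubharmonic functions near stratified sets}
\label{sec:strat}

In this section we prove Proposition \ref{prop:slabs}. We write $\cL_\rho(x;v)$ for the Levi form of $\rho$ at the point $x$, evaluated on the vector $v$.

The following proposition and its inductive proof are modeled on \cite[Proposition 2.1]{F}. There the strata are totally real and $r$ is essentially the squared distance from a stratum. We allow $r$ to vanish only to first order, so a stratum may be a strongly pseudoconvex hypersurface. Stratifications of a similar kind were used by Catlin \cite{C}, and Shcherbina \cite{Sh} has characterized the compact sets for which the conclusion holds.

\begin{proposition}
\label{prop:strat}
Let $S=S_0\supset S_1\supset\dots\supset S_{l+1}=\varnothing$ be compact sets in a complex manifold $X$. Assume that every point of $S_k\setminus S_{k+1}$, $0\le k\le l$, has an open neighborhood $V$ with a strongly plurisubharmonic function $r$ which vanishes on $S_k\cap V$. Then there is a strongly plurisubharmonic function near $S$.
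\end{proposition}

\begin{proof}
Let $p\in S_k\setminus S_{k+1}$, and let $V$ and $r$ be as in the statement. Choose real smooth functions $\chi,\chi_1$ with compact support in $V$ such that $\chi(p)=1$ and $\chi_1=1$ on the support of $\chi$. There is an $a>0$ such that $\cL_r(x;v)\ge a|\di\chi(v)|^2$ on $V$. Put
\[
	h_p=\chi^2r+\frac4a(\chi_1r)^2,
\]
extended by zero to $X$. At a point $x\in S_k\cap V$ we have $r(x)=0$, and hence
\[
	\cL_{h_p}(x;v)=\chi^2\cL_r(x;v)
	+4\chi\Re\bigl(\di\chi(v)\,\ol{\di r(v)}\bigr)+\frac8a\chi_1^2|\di r(v)|^2 .
\]
The middle term vanishes unless $\chi_1=1$, and its absolute value is at most $\frac a2\chi^2|\di\chi(v)|^2+\frac8a|\di r(v)|^2$. Therefore $\cL_{h_p}\ge\frac12\chi^2\cL_r$ on $S_k\cap V$. So $\cL_{h_p}$ is semipositive on all of $S_k$ and positive definite near $p$.

We now argue by descending induction on $k$. Suppose that $\rho$ is a smooth function on $X$ whose Levi form is positive definite on $S_{k+1}$; for $k=l$ take $\rho=0$. The points of $S_k$ where $\cL_\rho$ is not positive definite form a compact subset $T$ of $S_k\setminus S_{k+1}$. A suitable finite sum $h$ of the functions $h_p$ has $\cL_h\ge0$ on $S_k$ and $\cL_h>0$ on $T$. For large $C$, the Levi form of $\rho+Ch$ is then positive definite on $S_k$. The case $k=0$ proves the proposition.
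\end{proof}

\noindent{\it Proof of Proposition \ref{prop:slabs}.}
Choose a locally finite covering of $X$ by open sets $B_1,B_2,\dots$ with holomorphic coordinates $z^i$ mapping $B_i$ onto the unit ball. The function
\[
	\phi_i=i+\frac1{1-|z^i|^2}
\]
is a strongly plurisubharmonic exhaustion function on $B_i$. Extended by $+\infty$, it is continuous on $X$. Hence $\sigma_0=\min_i\phi_i$ is a finite positive continuous function on $X$. It is proper, since $\{\sigma_0\le a\}=\bigcup_{i\le a}\{\phi_i\le a\}$.

The level set $S=\{\sigma_0=a\}$ lies in the union of the finitely many compact sets $Y_i=\{\phi_i=a\}$, $i\le a$. Put $S_k=S\cap\bigcup_{i>k}Y_i$. Near a point of $S_k\setminus S_{k+1}$ the set $S_k$ is contained in $Y_{k+1}$, on which the strongly plurisubharmonic function $\phi_{k+1}-a$ vanishes. By Proposition \ref{prop:strat} there is a strongly plurisubharmonic function near $S$. As $\sigma_0$ is proper, this function is defined on $\sigma_0^{-1}(I_a)$ for some open interval $I_a\ni a$.

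Choose a sequence $0=a_0<a_1<\cdots$ tending to infinity such that each interval $[a_i,a_{i+3}]$ lies in one of the $I_a$. Let $H$ be an increasing homeomorphism of $[0,\infty)$ with $H(a_i)=10i$. The nonnegative part of any interval of length $20$ lies in some $[10i,10i+30]$, so $\sigma=H\circ\sigma_0$ has the required property.
\qed


\section{Almost holomorphic functions and Stein open sets}
\label{sec:almost}

In this section we prove Propositions \ref{prop:wall} and \ref{prop:slab}. Several ideas used here come from earlier work. Sums of localized peak functions are the basis of Donaldson's construction of symplectic hypersurfaces \cite{Do}, whose complements were studied by Giroux \cite{G}. Almost holomorphic sections with random coefficients were considered by Shiffman and Zelditch \cite{SZ}. Adding a high power of a holomorphic function to keep the zeros away from a given set is in the spirit of Duval and Sibony \cite{DS}. Since exponentially small lower bounds suffice for us, we do not need Donaldson's quantitative transversality theorem.

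Let $n=\dim W$. In what follows, $N$ is a large integer, and $C$ denotes various constants which are independent of $N$, of the points considered, and of the random coefficients. All estimates take place on fixed compact sets, where derivatives are measured in finitely many charts.

\begin{lemma}
\label{lem:random}
Let $\rho$ be strongly plurisubharmonic on $W$, let $K\subset W$ be compact, and let $V\Subset W$ be an open neighborhood of $K$. There is a $c_0>0$ with the following property.

Let $t=\rho-k^{-1}\log|g|$ be $\rho$-admissible of depth $b$. Choose a smooth function $\chi\colon W\to[0,1]$ with compact support in $\{t<b\}$ and equal to $1$ on $\{t\le b/2\}$. Let $0\le\beta\le b/2$ and $\epsilon>0$, and put
\[
	c=\min\{c_0,b/2\},\qquad G=\chi g^{N/k},\qquad \delta=e^{-N\epsilon}.
\]
For every large multiple $N$ of $k$ there is a random smooth function $u$ on $W$ such that $u$ and $\tau=\rho-N^{-1}\log|u|$ satisfy the following conditions.
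\begin{itemize}
\item[(a)] The function $u-G$ has support in $V$, and $|u-G|\le N^Ce^{N(\rho-\beta)}$.
\item[(b)] $|u|+|\nabla u|\le N^Ce^{N\rho}$ and $|\dibar u|+|\nabla\dibar u|\le N^Ce^{N(\rho-c)}$.
\item[(c)] $|\cL_\tau-\cL_\rho|\le N^Ce^{-Nc/3}$ on $\{\tau<c/3\}$.
\item[(d)] For each $x\in K$, the set $F=\{y\in K:\tau(y)\ge\beta+\epsilon\}$ meets $B(x,\delta)$ with probability at most $N^C\delta^2$.
\end{itemize}
Conditions {\rm (a)--(c)} hold for all values of the random coefficients.
\end{lemma}

\begin{proof}
Cover $K$ by finitely many charts. For $p\in K$ let $P_p$ be the Levi polynomial of $\rho$ at $p$, that is, the holomorphic quadratic polynomial with
\[
	\rho(z)=\Re P_p(z)+\cL_\rho(p;z-p)+O(|z-p|^3).
\]
There are $r,a>0$, independent of $p$, such that $B(p,r)$ lies in $V$ and in the chart, and such that on this ball
\[
	a\,\mathrm{dist}(\cdot,p)^2\le\rho-\Re P_p\le C\,\mathrm{dist}(\cdot,p)^2 .
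\]
Put $c_0=ar^2/4$. Choose smooth functions $0\le\chi_p\le1$, uniformly bounded in the $C^2$ norm, supported in $B(p,r)$ and equal to $1$ on $B(p,r/2)$. The functions $e_p=\chi_pe^{NP_p}$ satisfy
\begin{equation}
\label{eq:peak}
	|e_p|+|\nabla e_p|\le CNe^{N\rho},\qquad
	|\dibar e_p|+|\nabla\dibar e_p|\le CNe^{N(\rho-c_0)}.
\end{equation}
For large $N$ we also have $|e_p|\ge\frac12e^{N\rho}$ on $B(p,1/N)$.

Let $\Gamma$ be a maximal $1/N$-separated subset of $K$. It has at most $CN^{2n}$ points. Let $\xi_p$, $p\in\Gamma$, be independent and uniformly distributed in the closed unit disc, and put
\[
	u=G+e^{-N\beta}\sum_{p\in\Gamma}\xi_pe_p .
\]
Condition (a) follows from \eqref{eq:peak}. The function $\tilde t=\min\{t,b\}$ is locally Lipschitz on $W$. Since $|g^{N/k}|=e^{N(\rho-t)}$ and $\dibar G=g^{N/k}\dibar\chi$, we have
\begin{equation}
\label{eq:G}
	|G|+|\nabla G|\le CNe^{N(\rho-\tilde t)},\qquad
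	|\dibar G|+|\nabla\dibar G|\le CNe^{N(\rho-b/2)}.
\end{equation}
As $\tilde t\ge0$, this gives (b).

In local coordinates, $(\log u)_{i\bar j}=u_{i\bar j}/u-u_iu_{\bar j}/u^2$ wherever $u\ne0$. On $\{\tau<c/3\}$ we have $|u|>e^{N(\rho-c/3)}$. By (b), the Levi form of $\log|u|$ is therefore bounded there by $N^Ce^{-Nc/3}$. This proves (c).

To prove (d), put $\phi=\rho-\beta$, so that $F=\{y\in K:|u(y)|\le\delta e^{N\phi(y)}\}$. Suppose that $y\in F\cap B(x,\delta)$. By (a), $|G(y)|\le N^Ce^{N\phi(y)}$. We claim that
\[
	\tilde t(y)\ge\beta-\frac{C\log N}{N}.
\]
If $t(y)\le b/2$, this follows from $|G(y)|=e^{N(\rho(y)-t(y))}$. Otherwise it holds because $\beta\le b/2$.

For large $N$ we have $\delta\le1/N$. Hence the same bound for $\tilde t$, with a larger $C$, holds on $B(y,\delta)$, and $e^{N\phi}$ varies on this ball by a bounded factor. By \eqref{eq:peak} and \eqref{eq:G} we get $|\nabla u|\le N^Ce^{N\phi(x)}$ on $B(y,\delta)$, and so
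\begin{equation}
\label{eq:event}
	|u(x)|\le N^C\delta\,e^{N\phi(x)} .
\end{equation}
Pick $p\in\Gamma$ within distance $1/N$ of $x$, and fix all coefficients except $\xi_p$. Then $u(x)$ is an affine function of $\xi_p$ whose slope has modulus at least $\frac12e^{N\phi(x)}$. Thus \eqref{eq:event} confines $\xi_p$ to a disc of radius $2N^C\delta$, and (d) follows.
\end{proof}

\begin{lemma}
\label{lem:empty}
Let $K$ be a compact set of Minkowski dimension less than $2q$, and let $\delta=e^{-N\epsilon}$ with $\epsilon>0$. Let $F_1,\dots,F_q\subset K$ be independent random sets, depending on $N$, each of which meets any given ball $B(x,\delta)$, $x\in K$, with probability at most $N^C\delta^2$. Then the probability that $F_1\cap\dots\cap F_q$ is empty tends to $1$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Cover $K$ by at most $\delta^{-d}$ balls $B(x,\delta)$ with $x\in K$, where $d<2q$. If the sets have a common point, then they all meet one of these balls. The probability of this is at most $\delta^{-d}(N^C\delta^2)^q=N^{Cq}e^{-N\epsilon(2q-d)}$, which tends to zero.
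\end{proof}

\noindent{\it Proof of Proposition \ref{prop:slab}.}
Let $c=\min\{c_0,b/2\}$ be as in Lemma \ref{lem:random}, and put $\kappa=c/3$. Given $t_1,\dots,t_q$, $\eta$ and $\gamma$, apply that lemma to each $t_j$ with $\beta=2\eta$ and $\epsilon=\eta$; note that $\beta\le\kappa\le b/2$. We use the same large $N$ for all $j$, and independent coefficients. This gives functions $u_j,\tau_j$ and sets $F_j$. By Lemma \ref{lem:empty} we can fix the coefficients so that $F_1\cap\dots\cap F_q=\varnothing$.

By (b), $\tau_j\ge-CN^{-1}\log N\ge-\eta$ for large $N$. The set $\{\tau_j<\gamma\}$ is contained in $\{\tau_j<c/3\}$, and also in a compact set independent of $N$. On the latter set $\cL_{\rho-\gamma}$ has a positive lower bound, so (c) implies (i) for large $N$.

Outside $V$ we have $u_j=G_j$. Hence $\tau_j\ge t_j$ there, with equality where $t_j\le b/2$. This gives (ii).

Where $t_j<\eta$ we have $|G_j|>e^{N(\rho-\eta)}$, while $|u_j-G_j|\le N^Ce^{N(\rho-2\eta)}$ by (a). For large $N$ we get $\tau_j<\eta+N^{-1}\log2<\gamma$ at such points, which is (iii).

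Finally, each point of $K$ lies outside some $F_j$, and there $\tau_j<3\eta<\gamma$. This proves (iv).
\qed
\smallskip

\noindent{\it Proof of Proposition \ref{prop:wall}.}
Choose an open neighborhood $V\Subset W$ of $K$, and let $c$ be the smaller of the two constants $c_0$ given by Lemma \ref{lem:random} for $\theta^+$ and $\theta^-$. Put $c'=c/(2n+2)$. We shall show that $b=c'/2$ has the required property.

Given $\eta>0$, let $\epsilon=\frac12\min\{\eta,c'\}$. Apply Lemma \ref{lem:random} independently $q$ times to each of $\theta^+$ and $\theta^-$, with $\beta=0$ and with the empty admissible function of depth $2c$. We obtain functions $u_j^\pm,\tau_j^\pm$ and sets $F_j^\pm$. By Lemma \ref{lem:empty}, applied to the sets $F_j^+\cup F_j^-$, for every large $N$ we can fix the coefficients so that
\begin{equation}
\label{eq:cover}
	K\subset\bigcup_{j=1}^q\{\tau_j^+<\epsilon\}\cap\{\tau_j^-<\epsilon\}.
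\end{equation}
It remains to replace the functions $u_j^\pm$ by holomorphic ones. We treat one of them and drop the indices.

The set $D=\{\tau<c/3\}$ is contained in $V$. By (c), the function $\tau$ is strongly plurisubharmonic on $D$ for large $N$, and $\{\tau\le s\}$ is compact for $s<c/3$. Hence $D$ is Stein by Grauert's theorem. Let $\omega=i\di\dibar\theta$. For large $N$ we have $2Ni\di\dibar\theta+\mathrm{Ric}(\omega)\ge\omega$ on $V$. Under this condition, H\"ormander's $L^2$ theorem on Stein manifolds (see \cite[Chap.\ VIII, \S6]{Dbook}) gives a smooth function $v$ on $D$ with $\dibar v=\dibar u$ and
\begin{equation}
\label{eq:L2}
	\int_D|v|^2e^{-2N\theta}\,\omega^n\le\int_D|\dibar u|_\omega^2\,e^{-2N\theta}\,\omega^n\le N^Ce^{-2Nc}.
\end{equation}
The last inequality follows from (b).

Let $x\in\Omega:=\{\tau<c'\}$, and put $R=e^{-2Nc'}$. We have $|u(x)|>e^{N(\theta(x)-c')}$, so the gradient bound in (b) gives $|u|\ge\frac12e^{N(\theta(x)-c')}$ on $B(x,R)$ for large $N$. As $c'\le c/4$, this ball lies in $D$. We use the standard interior estimate (see \cite{HW})
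\[
	|v(x)|\le C\Bigl(R^{-n}\|v\|_{L^2(B(x,R))}+R\sup_{B(x,R)}|\dibar v|\Bigr).
\]
The weight $e^{N\theta}$ varies on the ball by a bounded factor. Hence \eqref{eq:L2} and (b) yield, for large $N$,
\[
	|v(x)|\le N^Ce^{N(\theta(x)+2nc'-c)}=N^Ce^{N(\theta(x)-2c')}\le\tfrac12|u(x)|.
\]
Thus $u-v$ is holomorphic and zero-free on $\Omega$. By (b), $|u-v|\le N^{C_1}e^{N\theta}$ on $\Omega$ for some constant $C_1$. Put
\[
	f=N^{-C_1}(u-v),\qquad t=\theta-\frac1N\log|f|\quad\text{on }\Omega .
\]
Then $t\ge0$ and $|t-\tau|\le CN^{-1}\log N$ on $\Omega$. For large $N$, the set $\{t\le c'/2\}$ is closed in the compact set $\{\tau\le3c'/4\}\subset\Omega$, so $t$ is $\theta$-admissible of depth $c'/2$. Furthermore, $\{\tau<\epsilon\}\subset\{t<\eta\}$. In view of \eqref{eq:cover}, this proves the proposition.
\qed

\medskip\noindent
{\bf A final remark.}
Theorem \ref{th:main} determines the least number of Stein open sets for every compact manifold, but it gives only an upper bound for noncompact ones. By the theorem of Behnke and Stein, one set suffices for a connected noncompact Riemann surface. The manifold $\C^n\setminus\{0\}$ needs $n$ sets, because $H^{n-1}(\C^n\setminus\{0\},\mathcal O)\ne0$. The best bound for connected noncompact manifolds of dimension $n\ge2$ is therefore $n$ or $n+1$, and we do not know which. Theorem \ref{th:E} shows that $n$ sets suffice to cover any closed subset of Minkowski dimension less than $2n$.

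\begin{thebibliography}{99}

\bibitem{C}
D.~Catlin, \emph{Global regularity of the $\bar\partial$-Neumann problem}, Proc. Sympos. Pure Math. \textbf{41}, Amer. Math. Soc., 1984, 39--49.

\bibitem{D90}
J.-P.~Demailly, \emph{Cohomology of $q$-convex spaces in top degrees}, Math. Z. \textbf{204} (1990), 283--295.

\bibitem{Dbook}
J.-P.~Demailly, \emph{Complex analytic and differential geometry}, online book, Institut Fourier, 2012.

\bibitem{Do}
S.~K.~Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. \textbf{44} (1996), 666--705.

\bibitem{DS}
J.~Duval and N.~Sibony, \emph{Polynomial convexity, rational convexity, and currents}, Duke Math. J. \textbf{79} (1995), 487--513.

\bibitem{FS}
J.~E.~Forn\ae ss and E.~L.~Stout, \emph{Spreading polydiscs on complex manifolds}, Amer. J. Math. \textbf{99} (1977), 933--960.

\bibitem{F}
F.~Forstneri\v c, \emph{A complex surface admitting a strongly plurisubharmonic function but no holomorphic functions}, arXiv:1210.8121.

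\bibitem{G}
E.~Giroux, \emph{Remarks on Donaldson's symplectic submanifolds}, Pure Appl. Math. Q. \textbf{13} (2017), 369--388.

\bibitem{GW}
R.~E.~Greene and H.~Wu, \emph{Embedding of open Riemannian manifolds by harmonic functions}, Ann. Inst. Fourier \textbf{25} (1975), 215--235.

\bibitem{HW}
L.~H\"ormander and J.~Wermer, \emph{Uniform approximation on compact sets in $\C^n$}, Math. Scand. \textbf{23} (1968), 5--21.

\bibitem{N}
R.~Narasimhan, \emph{The Levi problem for complex spaces II}, Math. Ann. \textbf{146} (1962), 195--216.

\bibitem{RV}
M.~Roth and R.~Vakil, \emph{The affine stratification number and the moduli space of curves}, CRM Proc. Lecture Notes \textbf{38}, Amer. Math. Soc., 2004, 213--227.

\bibitem{Sh}
N.~Shcherbina, \emph{On compacts possessing strictly plurisubharmonic functions}, arXiv:2004.14469.

\bibitem{SZ}
B.~Shiffman and S.~Zelditch, \emph{Asymptotics of almost holomorphic sections of ample line bundles on symplectic manifolds}, J. Reine Angew. Math. \textbf{544} (2002), 181--222.

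\end{thebibliography}
\end{document}
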